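\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HL}{\mathrm{M}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}

\begin{document}

\title[Carleson operators along polynomial maps]{Anisotropic Carleson operators along polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^p$ bounds, $1<p<\infty$, for maximal polynomial modulations of anisotropic singular integrals along arbitrary polynomial maps. This includes the Carleson operators along the parabola, along monomial curves and along paraboloids, with no restriction on the modulations. It also includes maximally modulated anisotropic H\"ormander multipliers on $\mathbb{R}^n$ of any smoothness $s>n/2$. The proof combines a time-frequency argument based on vector-valued inequalities with the inverse theorem for the Gowers norms.
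\end{abstract}
\subjclass[2020]{42B20, 42B25, 44A12, 11B30}
\keywords{Carleson operators, anisotropic dilations, singular Radon transforms, Gowers norms}

\maketitle

\section{Introduction}

Fix real numbers $\alpha_1,\dots,\alpha_n\ge 1$ with sum $|\alpha|$, and for $t\in\R^n$ put
\[ \delta_\lambda t=(\lambda^{\alpha_1}t_1,\dots,\lambda^{\alpha_n}t_n),\qquad \rho(t)=\max_i |t_i|^{1/\alpha_i}. \]
The maximal modulation of a bounded multiplier $m$ is
\[ \mathscr{C}_m f(x)=\sup_{N\in\R^n}\Big|\int_{\R^n}\widehat f(\xi)e^{ix\xi}m(\xi-N)\,d\xi\Big|. \]
Roos \cite{Roo} proved a weak $(2,2)$ bound for $\mathscr{C}_m$ when the $\alpha_i$ are integers and $m$ is dilation invariant with $\nu\ge 3|\alpha|+2$ derivatives away from the origin. He asked whether $\nu>|\alpha|/2$ suffices. He also asked about the much rougher multipliers of Hilbert transforms along monomial curves, which motivated his work. We answer both questions.

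Let $\psi\in C_c^\infty(\R^n\setminus\{0\})$ satisfy $\sum_{j\in\Z}\psi(\delta_{2^j}\xi)=1$ for $\xi\ne0$, and set
\[ \|m\|_{\mathscr{H}^s}=\sup_{j\in\Z}\|\psi\cdot (m\circ\delta_{2^j})\|_{H^s(\R^n)}. \]

\begin{thm}\label{thm:mult}
If $s>n/2$ and $1<p<\infty$, then
\[ \|\mathscr{C}_m f\|_p\le C\|m\|_{\mathscr{H}^s}\|f\|_p \]
for all Schwartz functions $f$, with $C$ independent of $m$ and $f$.
\end{thm}

Since $n\le|\alpha|$, this settles the first question. In the class $\mathscr{H}^s$ no $s<n/2$ gives even a weak $(2,2)$ bound (see Section \ref{sec:reduction}).

Theorem \ref{thm:mult} is a special case of our main result. Fix $0<\varepsilon\le1$. We call a sequence $K=(K_j)_{j\in\Z}$ in $L^1(\R^n)$ an \emph{admissible kernel} if $K_j$ is supported in $\{\rho\le 2^j\}$ and
\begin{equation}\label{eqn:kernel}
\int K_j=0,\qquad \|K_j\|_1\le 1,\qquad \|K_j(\cdot+h)-K_j\|_1\le (2^{-j}\rho(h))^\varepsilon
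\end{equation}
for all $j$ and $h$. For a polynomial map $\gamma:\R^n\to\R^{n'}$ of degree at most $D$ define
\[ \mathscr{C}_{K,\gamma}f(x)=\sup_{P}\sup_{j_1\le j_2}\Big|\sum_{j=j_1}^{j_2}\int_{\R^n}f(x-\gamma(t))e^{iP(t)}K_j(t)\,dt\Big|, \]
where $P$ runs through all real polynomials of degree at most $D$.

\begin{thm}\label{thm:main}
Let $1<p<\infty$. There is $C>0$, depending only on $\alpha,\varepsilon,D,p$, such that
\[ \|\mathscr{C}_{K,\gamma}f\|_{L^p(\R^{n'})}\le C\|f\|_{L^p(\R^{n'})} \]
for every admissible kernel $K$ and every polynomial map $\gamma$ of degree at most $D$.
\end{thm}

For $\gamma(t)=t$ and smooth isotropic kernels this is due to Carleson \cite{Car}, Hunt \cite{Hun} and Sj\"olin \cite{Sjo} for linear $P$, and to Lie \cite{Lie} and Zorin-Kranich \cite{ZK} for general $P$. Anisotropic H\"older continuous kernels are covered by Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{BDJST}; see also \cite{Bec1}. Low regularity versions of Lie's theorem were obtained by Becker and Durcik \cite{BD}.

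The main novelty is the curved case. For the paraboloid the problem goes back to Pierce and Yung \cite{PY}, who treated certain classes of polynomials without linear terms in dimensions $n\ge2$. Further restricted classes of modulations are treated in \cite{AMPY,BGH,HL1,Zha,Zhu}, and model problems in \cite{GPRY,Ram}. Becker \cite{Bec2} obtained the first bounds in the presence of a modulation symmetry. The closest earlier result is that of Hsu and Lie \cite{HL2}. They bound the operator along $\gamma(t)=(t,|t|^2)$ for all $1<p<\infty$ when $P=a\cdot\gamma$ and $a$ is confined to a subspace orthogonal to a nonzero vector of $\R^n\times\{0\}$. For the parabola this allows $P(t)=at^2$. The condition excludes quadratic modulation symmetries, and the case $P(t)=at$ is posed as an open problem in \cite{HL2}.\\

Our proof has two parts. The first reduces the theorem to an estimate at a single scale (Sections \ref{sec:model}--\ref{sec:forest}). We organize the operator by density, as in Fefferman's proof of Carleson's theorem \cite{Fef} and its developments \cite{Lie,ZK,BDJST}. The treatment of separated trees also comes from these works. At density $2^{-k}$ only $O(4^k)$ phases are in use near any point. By $\ell^q$-valued inequalities a supremum over these phases costs only $4^{k/q}$, a device familiar from \cite{GHS}. With mixed norms it also controls the $TT^*$ argument that produces decay in $k$.

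The second part is an inverse theorem (Section \ref{sec:single}): a function that correlates with polynomial phases along many translates of the moment curve correlates with one polynomial phase on the whole space. We use Bergelson's PET induction \cite{Ber} and a variant of the degree lowering method of Peluse and Prendiville \cite{PP} (compare also \cite{FK}). We then apply two deep results as black boxes: the quasipolynomial inverse theorem of Leng, Sah and Sawhney \cite{LSS} and Leng's equidistribution theorem \cite{Len}. The resulting decay $\exp(-ck^c)$ suffices, because the first part loses only a power of $k$ against it.

Section \ref{sec:curves} contains the applications to curves and surfaces. We write $A\lesssim B$ for $A\le CB$. The constants $C$ and $c>0$ may change from line to line.

\section{Carleson operators along monomial curves}\label{sec:curves}

The second question in \cite{Roo} concerns the multipliers
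\[ m_d(\xi,\eta)=p.v.\int_\R e^{i\xi t-i\eta t^d}\,\frac{dt}{t},\qquad d=2,3,\dots \]

\begin{cor}
For all $d\ge2$ and $1<p<\infty$ the operator $\mathscr{C}_{m_d}$ is bounded on $L^p(\R^2)$. In particular, so is the parabolic Carleson operator
\[ \sup_{N\in\R^2}\Big|p.v.\int_\R f(x-t,y-t^2)e^{iN_1t+iN_2t^2}\,\frac{dt}{t}\Big|. \]
\end{cor}

\begin{proof}
Take $\gamma(t)=(-t,t^d)$ and $K_j(t)=\theta(2^{-j}t)/t$, where $\theta$ is even, smooth and supported in $\{1/4\le|t|\le1\}$, and $\sum_j\theta(2^{-j}t)=1$ for $t\neq0$. A multiple of $K$ is admissible. Fourier inversion gives $\mathscr{C}_{m_d}f\le(2\pi)^2\mathscr{C}_{K,\gamma}f$, using the phases $P=N\cdot\gamma$. The second claim follows by a reflection in $x$.
\end{proof}

The same decomposition solves the problem of Pierce and Yung, which is the case $\gamma(t)=(t,|t|^2)$ of the next statement.

\begin{cor}
Suppose that $|K(t)|\le|t|^{-n}$ and $|\nabla K(t)|\le|t|^{-n-1}$, and that $K$ has integral zero over every annulus centered at the origin. Then for every polynomial map $\gamma$, every $D$ and $1<p<\infty$, the operator
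\[ \sup_{\deg P\le D}\ \sup_{0<r<R}\Big|\int_{r<|t|<R}f(x-\gamma(t))e^{iP(t)}K(t)\,dt\Big| \]
is bounded on $L^p$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to $K_j(t)=\theta(2^{-j}|t|)K(t)$. Sharp and smooth truncations differ by at most a multiple of the maximal average along $\gamma$, which is bounded on $L^p$ \cite[Ch.~XI]{Ste}.
\end{proof}

The parabolic operator is invariant under modulation of $f$ by the phases $x^2$, $x(y+x^2)$ and $(y+x^2)^2$, see \cite{Roo}. We will not need to classify such symmetries, since we work with all polynomial phases of bounded degree on the ambient space.

\section{Reduction to a model operator}\label{sec:reduction}

From now on $\gamma$ denotes the monomial map
\[ \gamma(t)=(t^\beta)_{1\le|\beta|\le D}\in\R^\ell. \]
We give the coordinate $x_\beta$ the exponent $\alpha\cdot\beta$, and write $\delta_\lambda$ and $\rho$ also for the resulting dilations and norm on $\R^\ell$. Then $\rho(x-y)$ is a metric and $\rho(\gamma(t))=\rho(t)$. Balls and distances refer to this metric.

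Fix $S\ge 1$. To each $x\in\R^\ell$ assign a real polynomial $P_x$ of degree at most $D$ and an interval $\mathcal{J}(x)\subset[-S,S]$ of integers. We assume that both depend measurably on $x$ and take finitely many values. Put
\[ T_jf(x)=\int f(x-\gamma(t))e^{iP_x(t)}K_j(t)\,dt,\qquad Tf(x)=\sum_{j\in\mathcal{J}(x)}T_jf(x). \]

\begin{thm}\label{thm:model}
Let $1<p<\infty$. Every bounded measurable set $E\subset\R^\ell$ has a subset $E'$ with $|E'|\ge|E|/2$ such that
\[ \|\one_{E'}Tf\|_p\lesssim\|f\|_p\qquad\text{for all } f. \]
The constant depends only on $\alpha,\varepsilon,D,p$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Taking $E\subset\{|Tf|>\lambda\}$ shows that $T$ has weak type $(p,p)$. By continuity in $P$ and monotone convergence, so does $\mathscr{C}_{K,\gamma}$. Marcinkiewicz interpolation gives the theorem for the monomial map.

A general map is, up to a translation, of the form $A\gamma$ with $A$ linear. We use the standard transference argument. Restrict the scales to $|j|\le S$, and put $f_x(y)=f(x+Ay)\one_{|y|\le R+R_S}$ with $R_S$ large. Then
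\[ \mathscr{C}_{K,A\gamma}f(x+Ay)=\mathscr{C}_{K,\gamma}f_x(y)\qquad\text{for }|y|\le R. \]
Integrate the $p$th powers in $x$ and $y$, and let $R\to\infty$ and then $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Let $\|m\|_{\mathscr{H}^s}=1$ and $0<\varepsilon<\min(1,s-n/2)$. Define $k_i$ by $\widehat{k_i}=\psi\cdot(m\circ\delta_{2^{-i}})$. Then $\int k_i=0$, and by the Cauchy--Schwarz inequality
\[ \int(1+\rho)^\varepsilon(|k_i|+|\nabla k_i|)\lesssim1. \]
Let $\chi,\phi$ be smooth and supported in $\{\rho\le1\}$, with $\chi=1$ near $0$ and $\int\phi=1$. Put $k_i^{-1}=0$, and for $l\ge0$ put
\[ k_i^l=k_i\,(\chi\circ\delta_{2^{-l}})-\phi\int k_i\,(\chi\circ\delta_{2^{-l}}),\qquad k_{i,l}=k_i^l-k_i^{l-1}. \]
Then $k_i=\sum_l k_{i,l}$. Each $k_{i,l}$ has mean zero, is supported in $\{\rho\le2^l\}$, and satisfies $\|k_{i,l}\|_1+\|\nabla k_{i,l}\|_1\lesssim2^{-\varepsilon l}$. Set
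\[ K_j(t)=\sum_{l\ge0}2^{(l-j)|\alpha|}k_{j-l,l}(\delta_{2^{l-j}}t). \]
Since $\sum_l2^{-\varepsilon l}\min(1,2^lr)\lesssim r^\varepsilon$, a multiple of $K$ is admissible. Moreover
\[ |\widehat{k_{i,l}}(\xi)|\lesssim2^{-\varepsilon l}\min(2^l\rho(\xi),1,\rho(\xi)^{-1}), \]
so $\sum_j\widehat{K_j}$ converges boundedly to $m$ away from the origin. Hence $\mathscr{C}_mf\le(2\pi)^n\mathscr{C}_{K,\mathrm{id}}f$, and Theorem \ref{thm:main} applies.
\end{proof}

To see that $s\ge n/2$ is necessary, let $m=\chi_0e^{i\lambda|\xi|^2}$ and $\widehat f=\chi_1e^{-i\lambda|\xi|^2}$. Here $\chi_0\ge0$ is a bump function supported away from $0$, and $\chi_1\in C_c^\infty$ equals one on the unit neighborhood of its support. The choice $N=x/(2\lambda)$ gives $\mathscr{C}_mf(x)\ge\int\chi_0$ for $|x|\le\lambda$. Thus $\|\mathscr{C}_mf\|_{2,\infty}\gtrsim\lambda^{n/2}\|f\|_2$, while $\|m\|_{\mathscr{H}^s}\lesssim\lambda^s$. We make no claim of sharpness within the smaller class of dilation invariant multipliers.

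\section{Boundedness of the model operator}\label{sec:model}

Let $\mathcal{D}_j$ be the standard grid of half-open boxes in $\R^\ell$ with side lengths $2^{\lfloor j\alpha\cdot\beta\rfloor}$. These grids are nested. We call $I\in\mathcal{D}_j$ a \emph{cube} of scale $j_I=j$. It has diameter at most $2^j$ and measure comparable to that of a ball of radius $2^j$. We write $I_j(x)$ for the cube in $\mathcal{D}_j$ containing $x$, and
\[ I^{(r)}=\{x:\operatorname{dist}(x,I)\le r2^{j_I}\},\qquad I^*=I^{(5)}. \]
For polynomials $R$ on $\R^n$ and $Q$ on $\R^\ell$ define
\[ \|R\|_j=\sup_{\rho(t)\le2^j}|R(t)-R(0)|,\qquad [Q]_{x,j}=\sup_{\rho(y)\le2^j}|Q(x-y)-Q(x)|. \]
Let $[Q]_I=[Q]_{x,j_I}$ with $x$ the center of $I$. The quantity
\[ u_j(x,Q)=\|P_x+Q(x-\gamma(\cdot))\|_j \]
measures how well the phase $Q$ cancels $P_x$ at scale $j$. It is nondecreasing in $j$. Let $\mathcal{Q}$ be the space of real polynomials on $\R^\ell$ of degree at most $D'$, where $D'$ is given by the following lemma.

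\begin{lemma}[Single scale estimate]\label{lem:single}
There is $D'=D'(n,D)$ with the following property. Let $I\in\mathcal{D}_j$, $X\subset I$ and $\lambda\ge2$, and suppose that
\[ |\{x\in X:u_j(x,Q)<\lambda\}|\le\lambda^{-1}|I|\qquad\text{for all }Q\in\mathcal{Q}. \]
Then $\|\one_XT_j\|_{2\to2}\lesssim\exp(-c(\log\lambda)^c)$.
\end{lemma}

\begin{lemma}[Density lemma]\label{lem:density}
There are a set $E'\subset E$ with $|E'|\ge|E|/2$ and integer valued measurable functions $-S-1=\sigma_0\le\sigma_1\le\dots\le S$ on $E$, eventually equal to $S$ at almost every point, such that the following holds for each $k\ge1$.
\begin{enumerate}
\item[(a)] For all $Q\in\mathcal{Q}$ and all cubes $I$ with $j_I\le S$,
\[ |\{x\in E\cap I:\sigma_k(x)<j_I,\ u_{\sigma_k(x)+1}(x,Q)<2^k\}|\lesssim2^{-k}|I|. \]
\item[(b)] There are finitely many pairs $\tau=(I_\tau,Q_\tau)$ of a cube and an element of $\mathcal{Q}$, and a partition of $E'\cap\{\sigma_k\ge-S\}$ into sets $E_\tau\subset I_\tau$, such that
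\begin{equation}\label{eqn:overlap}
\sum_\tau\one_{I_\tau^*}\lesssim4^k,
\end{equation}
and such that for $x\in E_\tau$ we have $\sigma_k(x)\le j_{I_\tau}$ and $u_{\sigma_k(x)}(x,Q_\tau)\le2^{Ck}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Boundary estimate]\label{lem:boundary}
Let $X\subset E'$, and let $j(x)\in(\sigma_{k-1}(x),\sigma_k(x)]$ be measurable on $X$. Then $Af(x)=\one_X(x)T_{j(x)}f(x)$ satisfies
\[ \|A\|_{2\to2}\lesssim\exp(-ck^c). \]
\end{lemma}

\begin{lemma}[Forest estimate]\label{lem:forest}
For $1<p<\infty$ there are $C_p,c_p>0$ with the following property. If $\mathcal{I}(x)\subset(\sigma_{k-1}(x)+C_pk,\sigma_k(x)-C_pk]$ is a possibly empty interval depending measurably on $x$, then
\[ \Big\|\one_{E'}(x)\sum_{j\in\mathcal{I}(x)}T_jf(x)\Big\|_p\lesssim2^{-c_pk}\|f\|_p. \]
\end{lemma}

These lemmas imply Theorem \ref{thm:model}. Indeed, the maximal function
\[ \mathcal{M}f(x)=\sup_j\int|f(x-\gamma(t))||K_j(t)|\,dt \]
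is bounded on $L^p$ for all $p>1$ (see Section \ref{sec:aux}), and $|Af|\le\mathcal{M}f$. By interpolation, Lemma \ref{lem:boundary} holds on every $L^p$, $1<p<\infty$, with a smaller $c$. Now split $\mathcal{J}(x)$ into its intersections with the intervals $(\sigma_{k-1}(x),\sigma_k(x)]$. The $k$th part of $\one_{E'}T$ consists of one operator as in Lemma \ref{lem:forest} and $O(k)$ operators as in Lemma \ref{lem:boundary}. Hence
\[ \|\one_{E'}T\|_{p\to p}\lesssim\sum_{k\ge1}\big(2^{-c_pk}+k\exp(-ck^c)\big)\lesssim1. \]

We end the section with a list of auxiliary estimates, which are proved in Section \ref{sec:aux}. All polynomials are real and of bounded degree. For $i\le j$,
\begin{gather}
\|R\|_i\lesssim2^{i-j}\|R\|_j,\qquad 2^{j-i}[Q]_{x,i}\lesssim[Q]_{x,j}\lesssim2^{C(j-i)}[Q]_{x,i},\label{eqn:growth}\\
[Q]_{x,j}\lesssim[Q]_{x',j}\quad\text{if }\rho(x-x')\lesssim2^j.\label{eqn:center}
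\end{gather}
For nonconstant $Q$ and $\theta>0$,
\begin{equation}\label{eqn:trans}
|\{x\in I:\|Q(x-\gamma(\cdot))\|_{j_I}\le\theta[Q]_I\}|\lesssim\theta^c|I|.
\end{equation}
Fix a smooth $\varphi\ge0$ on $\R^\ell$ supported in $\{\rho\le1\}$, with $\int\varphi=1$ and $\varphi(0)>0$. Let $\varphi_i$ be its $L^1$-normalized dilate to radius $2^i$. For a polynomial $R(t,v)$ and all $i,j$,
\begin{equation}\label{eqn:osc}
\Big|\iint e^{iR(t,v)}K_j(t)\varphi_i(v)\,dt\,dv\Big|\lesssim(1+\|R(\cdot,0)\|_j)^{-c}.
\end{equation}
Let $\mu_j^R$ be the image of the measure $e^{iR(t)}K_j(t)\,dt$ under $\gamma$, and let $\mu_j=\mu_j^0$. Then
\begin{equation}\label{eqn:decay}
|\widehat{\mu_j^R}(\xi)|\lesssim(1+\|R\|_j)^c(1+2^j\rho(\xi))^{-c}
\end{equation}
for some $c\le1/2$. Let $\HL$ be the uncentered Hardy--Littlewood maximal operator over balls, and let $\HL_{3/2}g=(\HL|g|^{3/2})^{2/3}$. For a sequence $\omega=(\omega_j)$ of measures put
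\[ \mathcal{H}_\omega f=\sup_{-S\le j_1\le j_2\le S}\Big|\sum_{j=j_1}^{j_2}\omega_j*f\Big|. \]
Given $L\ge1$, let $\kappa_j=\mu_j*\varphi_{j-L}$. It is supported in $\{\rho\le2^{j+1}\}$, and
\begin{equation}\label{eqn:lip}
|\kappa_j*h(x)-\kappa_j*h(x')|\lesssim2^{CL}2^{-j}\rho(x-x')\,\HL h(x')\quad\text{if }\rho(x-x')\le2^j.
\end{equation}
The same holds for the adjoint kernel $\kappa_j^*(x)=\overline{\kappa_j(-x)}$. Finally, for $1<p,q,r<\infty$,
\begin{gather}
\|\mathcal{H}_{\mu-\kappa}f\|_p\lesssim2^{-c_pL}\|f\|_p,\label{eqn:tail}\\
\|(\mathcal{H}_\kappa f_{ab})\|_{L^p(\ell^q_a(\ell^r_b))}\lesssim L\,\|(f_{ab})\|_{L^p(\ell^q_a(\ell^r_b))}.\label{eqn:vector}
\end{gather}
The estimate \eqref{eqn:vector} also holds for $\HL$, without the factor $L$.

\section{Proof of the density lemma}\label{sec:density}

In this section all cubes have scale in $[-S,S]$. For a cube $I$ and $Q\in\mathcal{Q}$ put
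\[ E_k(I,Q)=\{x\in E\cap I:u_{j_I}(x,Q)<2^k\}. \]
Call $(I,Q)$ \emph{heavy} if $|E_k(I,Q)|>2^{-k}|I|$. Let $\sigma_k(x)$ be the largest $j\in[-S,S]$ such that $u_j(x,Q)<2^k$ for some heavy pair $(I,Q)$ with $I\supset I_j(x)$. If there is no such $j$, let $\sigma_k(x)=-S-1$. This function is measurable, because $u_j(\cdot,Q)$ is continuous on each level set of $P_x$. It is nondecreasing in $k$. If $|E\cap I_S(x)|>0$, then the pair $(I_S(x),0)$ shows that $\sigma_k(x)=S$ for large $k$.

To prove (a), let $\mathcal{F}$ consist of the cubes $J\subset I$ such that no cube containing $J$ forms a heavy pair with $Q$. If $x$ belongs to the set in (a), then $I_{\sigma_k(x)+1}(x)\in\mathcal{F}$ by the maximality of $\sigma_k(x)$. Let $J(x)$ be the smallest cube in $\mathcal{F}$ containing $x$. Then $x\in E_k(J(x),Q)$, and this set has measure at most $2^{-k}|J(x)|$. Each cube $J(x)$ has scale $-S$ or has a child outside $\mathcal{F}$. The cubes outside $\mathcal{F}$ whose parent lies in $\mathcal{F}$ are pairwise disjoint. So the distinct cubes $J(x)$ have total measure $O(|I|)$, and (a) follows.

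To prove (b), let $N=C_04^k$ and $\Lambda=2^{C_1k}$ with large integers $C_0$ and $C_1$. We go through the cubes meeting $E$ in order of decreasing scale and select heavy pairs. At the cube $I$, consider the pairs $(I',Q')$ selected so far with $I'\supset I$. As long as there are fewer than $N$ of them, and some heavy $(I,Q)$ satisfies $[Q-Q']_I>\Lambda$ for all of them, we select such a pair $(I,Q)$.

In this situation $\|(Q-Q')(x-\gamma(\cdot))\|_{j_I}\le2^{k+1}$ on $E_k(I,Q)\cap E_k(I',Q')$. By \eqref{eqn:trans}, these intersections have total measure $\lesssim N(2^k/\Lambda)^c|I|$. This is at most $2^{-k-1}|I|$ if $C_1$ is large in terms of $C_0$. So each selected pair covers a new part of $E$ of measure at least $2^{-k-1}|I|$, and
\[ \sum_\tau|I_\tau|\le2^{k+1}|E|. \]
For large $C_0$, the set $X_k=\{\sum_\tau\one_{I_\tau^{(11)}}\ge N\}$ therefore has measure at most $2^{-k-1}|E|$. Let $E'=E\setminus\bigcup_kX_k$.

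Let $x\in E'$ with $j=\sigma_k(x)\ge-S$, and let $(I,Q)$ be as in the definition of $\sigma_k(x)$. Fewer than $N$ selected pairs have a cube containing $x$. Hence some selected $\tau$ satisfies $I_\tau\supset I$ and $[Q-Q_\tau]_I\le\Lambda$. Then $j\le j_{I_\tau}$ and $u_j(x,Q_\tau)\le2^k+C\Lambda$. We put $x$ into $E_\tau$ for the first $\tau$ with $x\in I_\tau$ that has these two properties, and we discard all $\tau$ with $E_\tau=\emptyset$.

Finally, fix $w$. Among the remaining $\tau$ with $w\in I_\tau^*$ choose one of least scale, and take a point $x$ in its set $E_\tau$. Then $x\in I_{\tau'}^{(11)}$ for every remaining $\tau'$ with $w\in I_{\tau'}^*$. Since $x\notin X_k$, this gives \eqref{eqn:overlap}. \qed

\section{Proof of the boundary estimate}\label{sec:boundary}

The following notation is used in this section and the next. Fix $k$, and put $a=\sigma_{k-1}$ and $b=\sigma_k$. Let $\tau$ run through the pairs of Lemma \ref{lem:density}(b). For $x\in E_\tau$ let
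\[ R_x(t)=P_x(t)+Q_\tau(x-\gamma(t)),\qquad h_\tau=\one_{I_\tau^*}e^{-iQ_\tau}f. \]
Then for $j\le b(x)$,
\begin{equation}\label{eqn:demod}
T_jf(x)=\int h_\tau(x-\gamma(t))e^{iR_x(t)}K_j(t)\,dt,\qquad\|R_x\|_j\lesssim2^{j-b(x)}2^{Ck}.
\end{equation}
For $Q\in\mathcal{Q}$ put
\[ W(Q)=\{x\in E:a(x)<S,\ u_{a(x)+1}(x,Q)<2^{k-1}\}. \]
If $k\ge2$, then Lemma \ref{lem:density}(a) and H\"older's inequality give, for $j_I\le S$,
\begin{equation}\label{eqn:thin}
\int_{I\cap W(Q)\cap\{a<j_I\}}|g|\lesssim2^{-k/3}|I|\inf_I\HL_{3/2}g.
\end{equation}

We turn to Lemma \ref{lem:boundary}. Since $|Af|\le\mathcal{M}f$, we may assume that $k$ is large. Let $L$ be a large constant multiple of $k$. For $x\in X\cap E_\tau$ and $j=j(x)$ define
\[ \widetilde Af(x)=\int(\varphi_{j-L}*h_\tau)(x-\gamma(t))e^{iR_x(t)}K_j(t)\,dt, \]
and let $\widetilde Af=0$ outside $X$. The cutoff $\one_{I_\tau^*}$ has no effect on this expression. We claim that
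\begin{equation}\label{eqn:mollify}
\|A-\widetilde A\|_{2\to2}\lesssim2^{-k}.
\end{equation}
The ball $\{R:R(0)=0,\ \|R\|_j\lesssim2^{Ck}\}$ has a $2^{-k}$-net $\mathcal{R}_j$ with at most $2^{Ck}$ elements. Replacing $R_x-R_x(0)$ by an element of the net changes $(A-\widetilde A)f$ by $O(2^{-k}\mathcal{M}(|f|+\HL f))$. The squared $L^2$ norm of what remains is at most
\[ \sum_\tau\sum_j\sum_{R\in\mathcal{R}_j}\|\mu_j^R*(h_\tau-\varphi_{j-L}*h_\tau)\|_2^2. \]
We have $|1-\widehat{\varphi_{j-L}}(\xi)|\lesssim\min(1,2^{j-L}\rho(\xi))$. By Plancherel's theorem, \eqref{eqn:decay} and \eqref{eqn:overlap}, the sum is $\lesssim2^{Ck-cL}\|f\|_2^2$. This proves \eqref{eqn:mollify}.

Let $\widetilde A_j=\one_{\{j(x)=j\}}\widetilde A$. By Lemma \ref{lem:density}(a) at level $k-1$, the set $\{j(x)=j\}\cap I$ satisfies the hypothesis of Lemma \ref{lem:single} with $\lambda=c2^k$, for each $I\in\mathcal{D}_j$. Since $T_j$ is local at scale $2^j$, that lemma and \eqref{eqn:mollify} give $\|\widetilde A_j\|_{2\to2}\lesssim\exp(-ck^c)$. The sets $\{j(x)=j\}$ are disjoint, so
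\begin{equation}\label{eqn:TT}
\|\widetilde A^*g\|_2^2\lesssim L\exp(-ck^c)\|g\|_2^2+\sum_j|\langle g,\widetilde A_jH_j\rangle|,\qquad H_j=\sum_{j'<j-2L}\widetilde A_{j'}^*g.
\end{equation}
We will show that for all $j\le S$, $Q\in\mathcal{Q}$ and $w\in\R^\ell$,
\begin{equation}\label{eqn:pointwise}
|\varphi_{j-L}*(e^{-iQ}H_j)(w)|\lesssim2^{-ck}\HL_{3/2}g(w).
\end{equation}
Then the sum in \eqref{eqn:TT} is $\lesssim2^{-ck}\int|g|\,\mathcal{M}\HL_{3/2}g\lesssim2^{-ck}\|g\|_2^2$, and the lemma follows.

The left side of \eqref{eqn:pointwise} equals $|\sum_{j'<j-2L}\langle g,\widetilde A_{j'}\phi\rangle|$, where $\phi(y)=\varphi_{j-L}(w-y)e^{iQ(y)}$. For $x\in E_\tau$ with $j(x)=j'<j-2L$ we have
\begin{gather*}
\widetilde A_{j'}\phi(x)=\iint\varphi_{j-L}(w-x+\gamma(t)+v)\,e^{i\Theta(t,v)}K_{j'}(t)\varphi_{j'-L}(v)\,dt\,dv,\\
\Theta(t,v)=(Q-Q_\tau)(x-\gamma(t)-v)+R_x(t).
\end{gather*}
This vanishes unless $x$ lies in the ball $B$ of radius $2^{j-L+1}$ around $w$. The first factor is $\varphi_{j-L}(w-x)+O(2^{-L}|B|^{-1})$, and $\|\Theta(\cdot,0)\|_{j'}=u_{j'}(x,Q)$. So \eqref{eqn:osc} yields
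\[ |\widetilde A_{j'}\phi(x)|\lesssim|B|^{-1}\one_B(x)\big(2^{-L}+(1+u_{j'}(x,Q))^{-c}\big). \]
If $x\notin W(Q)$, then $u_{j'}(x,Q)\ge2^{k-1}$. These points contribute $O(2^{-ck}\HL g(w))$. The other points satisfy $a(x)<j-L$, and we apply \eqref{eqn:thin} to the $O(1)$ cubes of scale $j-L$ that meet $B$. This proves \eqref{eqn:pointwise}. \qed

\section{Proof of the forest estimate}\label{sec:forest}

Let $L=C_2k$ and $L'=C_pk$. The integer $C_2$ is large depending on $p$, and $C_p$ is large depending on $C_2$. Define $V=\sum_\tau V_\tau$, where
\[ V_\tau f(x)=\one_{E_\tau}(x)\,e^{iR_x(0)}\sum_{j\in\mathcal{I}(x)}\kappa_j*(e^{-iQ_\tau}f)(x). \]
We pass from the operator in Lemma \ref{lem:forest} to $V$ in two steps. By \eqref{eqn:demod}, replacing $R_x(t)$ by $R_x(0)$ costs $O(2^{Ck-L'}\mathcal{M}f)$. By \eqref{eqn:tail} and \eqref{eqn:overlap}, replacing $\mu_j$ by $\kappa_j$ then costs at most
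\[ \Big(\sum_\tau\|\mathcal{H}_{\mu-\kappa}h_\tau\|_p^p\Big)^{1/p}\lesssim4^k2^{-c_pL}\|f\|_p \]
in $L^p$. Both errors are $O(2^{-k}\|f\|_p)$.

Next, $|Vf|\le(\sum_\tau|\mathcal{H}_\kappa h_\tau|^q)^{1/q}$. By \eqref{eqn:vector} and \eqref{eqn:overlap},
\[ \|V\|_{p_1\to p_1}\lesssim_{p_1,q}L\,4^{k/q}\qquad\text{for all }1<p_1,q<\infty. \]
We can take $q$ as large as we like. So by interpolation it suffices to prove, for $k\ge2$, that
\begin{equation}\label{eqn:V}
\|V^*g\|_2^2=\sum_{\tau,\tau'}\langle V_\tau^*g,V_{\tau'}^*g\rangle\lesssim2^{-k/5}\|g\|_2^2.
\end{equation}
The function $V_\tau^*g$ is supported in $I_\tau^{(1)}$ and depends only on $g_\tau=g\one_{E_\tau}$. Let $Z_\tau=W(Q_\tau)\cap I_\tau^*$, and put
\[ B_{\tau\tau'}=|V_{\tau'}^*(g\one_{Z_\tau})|,\qquad A_{\tau\tau'}=\one_{I_{\tau'}^*}\big(|V_\tau^*g|+|V_\tau^*(g\one_{Z_{\tau'}})|\big). \]
Split $g$ according to $Z_\tau$ in the second factor of the inner product, and then according to $Z_{\tau'}$ in the first. This gives
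\begin{gather}
|\langle V_\tau^*g,V_{\tau'}^*g\rangle|\le\int A_{\tau\tau'}B_{\tau\tau'}+\int A_{\tau'\tau}B_{\tau'\tau}+|\Omega_{\tau\tau'}|,\label{eqn:split}\\
\Omega_{\tau\tau'}=\langle V_\tau^*(g\one_{Z_{\tau'}^c}),V_{\tau'}^*(g\one_{Z_\tau^c})\rangle.\nonumber
\end{gather}

\subsection{The case of nearby phases}
Let $q=100$, and let $Y=\ell^{q'}_\tau(\ell^q_{\tau'})$, with dual $Y^*=\ell^q_\tau(\ell^{q'}_{\tau'})$. Since $|V_\tau h|\le\one_{E_\tau}\mathcal{H}_\kappa(e^{-iQ_\tau}h)$, the dual form of \eqref{eqn:vector} is
\[ \|(V_\tau^*g_{\tau\tau'})\|_{L^2(Y)}\lesssim L\|(\one_{E_\tau}g_{\tau\tau'})\|_{L^2(Y)}. \]
The sets $E_\tau$ are disjoint, and the sets $Z_{\tau'}\subset I_{\tau'}^*$ have overlap $O(4^k)$. Therefore
\begin{equation}\label{eqn:A}
\|(A_{\tau\tau'})\|_{L^2(Y)}\lesssim L\,4^{k/q}\|g\|_2.
\end{equation}
We claim that
\begin{equation}\label{eqn:B}
\|(B_{\tau\tau'})\|_{L^2(Y^*)}\lesssim L\,4^{k/q}2^{-k/3}\|g\|_2.
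\end{equation}
Let $(h_{\tau\tau'})$ have norm one in $L^2(Y)$, and put
\[ H_\tau=\sup_{\tau'}\big(\mathcal{H}_\kappa(e^{-iQ_{\tau'}}h_{\tau\tau'})+\HL h_{\tau\tau'}\big). \]
By \eqref{eqn:vector}, $\|(H_\tau)\|_{L^2(\ell^{q'})}\lesssim L$. Every $j\in\mathcal{I}(x)$ exceeds $a(x)+L'$, and $2^{CL-L'}\le1$. So \eqref{eqn:lip} and the disjointness of the $E_{\tau'}$ give
\[ \sum_{\tau'}|V_{\tau'}h_{\tau\tau'}(x)|\lesssim\inf_{I_{a(x)+1}(x)}H_\tau. \]
If this infimum exceeds $\lambda$, then $x$ lies in one of the maximal cubes $I\subset\{H_\tau>\lambda\}$ of scale at most $S$, and $a(x)<j_I$. Apply \eqref{eqn:thin} to these disjoint cubes and integrate in $\lambda$. We obtain
\[ \sum_{\tau'}|\langle V_{\tau'}^*(g\one_{Z_\tau}),h_{\tau\tau'}\rangle|\lesssim2^{-k/3}\int\HL_{3/2}(g\one_{I_\tau^*})\,H_\tau. \]
The vector-valued maximal inequality and \eqref{eqn:overlap} give
\[ \|(\HL_{3/2}(g\one_{I_\tau^*}))\|_{L^2(\ell^q)}\lesssim4^{k/q}\|g\|_2. \]
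Summing in $\tau$ and using H\"older's inequality proves \eqref{eqn:B}.

By \eqref{eqn:A} and \eqref{eqn:B}, the first two terms in \eqref{eqn:split} contribute $O(L^22^{k/25-k/3}\|g\|_2^2)$ to \eqref{eqn:V}. This is acceptable.

\subsection{The case of separated phases}
We estimate $\Omega_{\tau\tau'}$. By symmetry assume $j_{I_{\tau'}}\le j_{I_\tau}$. We may also assume that $I_\tau^{(1)}$ meets $I_{\tau'}^{(1)}$, so that $I_{\tau'}^{(2)}\subset I_\tau^*$. Let $\Phi=Q_\tau-Q_{\tau'}$. Then
\begin{gather*}
\Omega_{\tau\tau'}=\int e^{i\Phi}F\overline{F'},\\
F=e^{-iQ_\tau}V_\tau^*(g\one_{Z_{\tau'}^c}),\qquad F'=e^{-iQ_{\tau'}}V_{\tau'}^*(g\one_{Z_\tau^c}).
\end{gather*}
Here $F=\sum_j\kappa_j^**g_j$, where $|g_j|\le|g_\tau|$ and $g_j$ is supported on the points $x\in E_\tau\setminus Z_{\tau'}$ with $j\in\mathcal{I}(x)$. The function $F'$ has the same form. Its points lie in $E_{\tau'}\setminus W(Q_\tau)$, because $E_{\tau'}\subset I_\tau^*$.

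Let $x\in E_{\tau'}\setminus W(Q_\tau)$ and $j\in\mathcal{I}(x)$. Then $u_{a(x)+1}(x,Q_\tau)\ge2$, while $u_{a(x)+1}(x,Q_{\tau'})\le1$ by \eqref{eqn:demod}. Hence $[\Phi]_{x,a(x)+1}\ge1$, and \eqref{eqn:growth} gives
\begin{equation}\label{eqn:sep}
[\Phi]_{x,j}\gtrsim2^{L'}.
\end{equation}
The same holds with $\tau$ and $\tau'$ exchanged. In particular $F'=0$ if $\Phi$ is constant.

Otherwise, partition $\R^\ell$ into the maximal cubes $J$ with $[\Phi]_J\le2^{L'/2}$. By maximality $[\Phi]_J\gtrsim2^{L'/2}$, so \eqref{eqn:vdc} below gives
\begin{equation}\label{eqn:Josc}
\Big|\int_Je^{i\Phi}\Big|\lesssim2^{-cL'}|J|.
\end{equation}
If \eqref{eqn:sep} holds and $\operatorname{dist}(x,J)\le2^{j+1}$, then \eqref{eqn:growth} and \eqref{eqn:center} force
\begin{equation}\label{eqn:gap}
j\ge j_J+cL'.
\end{equation}
Consider a cube $J$ on which $F'$ does not vanish identically. All scales that contribute to $F'$ on $J$ satisfy \eqref{eqn:gap}. It follows that $j_{I_{\tau'}}\ge j_J+cL'$ and $J\subset I_{\tau'}^{(2)}$. All scales that contribute to $F$ on $J$ satisfy \eqref{eqn:gap} as well. Indeed, a contributing point $x$ either lies outside $W(Q_{\tau'})$, and then \eqref{eqn:sep} applies, or it lies outside $I_{\tau'}^*$, and then $j\ge j_{I_{\tau'}}$.

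By \eqref{eqn:lip}, the oscillation of $F$ on $J$ is therefore $\lesssim2^{CL-cL'}\inf_J\HL g_\tau$, and likewise for $F'$. Together with \eqref{eqn:Josc} this gives
\[ \Big|\int_Je^{i\Phi}F\overline{F'}\Big|\lesssim2^{CL-cL'}\int_J(|F|+\HL g_\tau)(|F'|+\HL g_{\tau'}). \]
These cubes $J$ lie in $I_\tau^*\cap I_{\tau'}^*$. We sum over $J,\tau,\tau'$ and use the Cauchy--Schwarz inequality, \eqref{eqn:overlap} and the bound $\|V_\tau\|_{2\to2}\lesssim L$:
\[ \sum_{\tau,\tau'}|\Omega_{\tau\tau'}|\lesssim2^{CL-cL'}\sum_{\tau,\tau'}\|A_{\tau\tau'}+\one_{I_{\tau'}^*}\HL g_\tau\|_2^2\lesssim2^{CL-cL'}4^kL^2\|g\|_2^2. \]
For large $C_p$ this is $O(2^{-k}\|g\|_2^2)$, which completes the proof of \eqref{eqn:V}. \qed

\section{Proof of the single scale estimate}\label{sec:single}

Let $0<\eta<1/10$. In this section $M$ denotes a quantity of the form $\exp(C(\log1/\eta)^C)$. The constant $C$ may grow from one occurrence to the next, which happens a bounded number of times. We call a function \emph{standard} if it is bounded by a constant and supported in a fixed bounded set. Constants may depend on these bounds.

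Let $\gamma_d(t)=(t,t^2,\dots,t^d)$. Fix $R\ge1$ and $D_1\ge1$, and define
\[ \mathcal{B}(f)=\int_{\R^d}\sup_{\deg P\le D_1}\Big|\int_{-R}^Rf(z-\gamma_d(t))e^{iP(t)}\,dt\Big|\,dz. \]

\begin{thm}\label{thm:inverse}
If $f$ is a standard function on $\R^d$ with $\mathcal{B}(f)\ge\eta$, then there is a real polynomial $Q$ of bounded degree with $|\langle f,e^{iQ}\rangle|\ge1/M$.
\end{thm}

\begin{proof}[Proof of Lemma \ref{lem:single}]
After rescaling and translating, $j=0$ and $I\subset[0,1]^\ell$. Suppose that $\|\one_XT_0\|_{2\to2}\ge\eta$. We must show that $\lambda\le M$.

By \eqref{eqn:kernel}, mollifying $K_0$ gives a smooth function $\psi$ of bounded support with $\|K_0-\psi\|_1\le\eta/4$, whose derivatives up to any fixed order are bounded by $M$. Let $T'$ be $T_0$ with $K_0$ replaced by $\psi$. There is $g$ supported in $X$ with $\|g\|_2=1$ and $\|T'^*g\|_2\ge\eta/2$.

By \eqref{eqn:vdc}, the image under $\gamma$ of a smooth bump has a Fourier transform with power decay. By Sobolev embedding, convolution with it maps $L^r$ to $L^2$ for some $r<2$. So $\|T'^*\|_{r\to2}\le M$, and we may discard the part of $g$ where $|g|>M$. After renormalizing, $|g|\le\one_X$, and $f=T'^*g$ is standard with $\|f\|_2\ge1/M$. Since $\|f\|_2^2=\langle T'f,g\rangle$,
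\[ \int\sup_{\deg P\le D}\Big|\int f(x-\gamma(t))e^{iP(t)}\psi(t)\,dt\Big|\,dx\ge1/M. \]

Let $e=D+1$, and use the coordinates
\[ t=t^0+(u,u^e,\dots,u^{e^{n-1}}),\qquad t^0\in\{0\}\times\R^{n-1},\quad u\in\R. \]
In these coordinates, expand $\psi$ in a Fourier series on a cube $[-R,R]^n$, absorb the linear phases into $P$, and fix a suitable $t^0$. The components of $\gamma(t)$ become monic polynomials in $u$ of distinct positive degrees. Hence $\gamma(t)=\gamma(t^0)+A\gamma_d(u)$ with $d=De^{n-1}$, where the matrix $A$ has bounded entries and a unitriangular $\ell\times\ell$ minor.

Write $y=(y',y'')\in\R^d$, with $y'$ corresponding to this minor. For a large constant $R'$, the function $\widetilde f(y)=f(Ay)\one_{|y''|\le R'}$ is standard and satisfies $\mathcal{B}(\widetilde f)\ge1/M$ with $D_1=d$. Apply Theorem \ref{thm:inverse} and fix a suitable $y''$. Since $y'\mapsto Ay$ is affine and preserves volume, we get a polynomial $Q$ on $\R^\ell$ of bounded degree $D'$ with
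\[ 1/M\le|\langle f,e^{iQ}\rangle|=|\langle g,T'e^{iQ}\rangle|\le M\int_X(1+u_0(x,Q))^{-c}\,dx. \]
The last step uses \eqref{eqn:vdc}. Hence $|\{x\in X:u_0(x,Q)<M\}|>1/M$, and the hypothesis gives $\lambda\le M$.
\end{proof}

We prove Theorem \ref{thm:inverse} by induction on $d$. If $d=1$, then $f$ correlates with a polynomial phase on some interval. We remove the indicator of the interval by smoothing it and expanding it in a Fourier integral. From now on let $d\ge2$, and assume the theorem for $d-1$.

Given a measurable family $P_z$ of real polynomials of degree at most $D_1$, put
\[ Uf(z)=\int_{-R}^Rf(z-\gamma_d(t))e^{iP_z(t)}\,dt. \]
A \emph{dual function} is a function $F=U^*g$ with $g$ standard. It is itself standard, and
\[ F=\int_{-R}^RF^t\,dt,\qquad F^t(w)=g(w+\gamma_d(t))\exp(-iP_{w+\gamma_d(t)}(t)). \]
Moreover $\|F\|_2^2=\langle UF,g\rangle\lesssim\mathcal{B}(F)$.

\subsection{Control by Gowers norms}
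Let $\Delta_hf(w)=f(w+h)\overline{f(w)}$, and write $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_r}$ for a tuple $h$. For subspaces $V_1,\dots,V_r$ of $\R^d$, the box norm is defined by
\[ \|f\|_{V_1,\dots,V_r}^{2^r}=\int_{V_1\times\dots\times V_r}\int_{\R^d}\Delta_hf(w)\,dw\,dh. \]
It is symmetric in the $V_i$. It is the Gowers norm $U^r$ if all $V_i=\R^d$. Let $\mathcal{C}$ denote complex conjugation.

We use the Gowers--Cauchy--Schwarz inequality and two other standard consequences of the Cauchy--Schwarz inequality. In both, $b_i$ is bounded and independent of $h_i$. First, for standard $\Xi$,
\begin{equation}\label{eqn:box1}
\Big|\int\Xi(h)\prod_{i=1}^rb_i(h)\,dh\Big|^{2^r}\lesssim\iint\prod_{\omega\in\{0,1\}^r}\mathcal{C}^{|\omega|}\Xi(h^\omega)\,dh^0dh^1,
\end{equation}
where $h^\omega=(h_1^{\omega_1},\dots,h_r^{\omega_r})$. Second, if $f$ is standard and each $b_i$ has bounded support in its remaining variables, then
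\begin{equation}\label{eqn:box2}
\Big|\iint f(w+h_1+\dots+h_r)\prod_{i=1}^rb_i(w,h)\,dh\,dw\Big|\lesssim\|f\|_{V_1,\dots,V_r}.
\end{equation}
In particular $|\langle f,e^{iQ}\rangle|\lesssim\|f\|_{U^r}$ if $\deg Q<r$. Let $V=\R e_d$ be the last coordinate axis.

\begin{lemma}\label{lem:PET}
For some bounded number $r\ge2$ of copies of $V$, all standard $f$ satisfy $\mathcal{B}(f)\lesssim\|f\|_{V,\dots,V}^c$.
\end{lemma}

\begin{proof}
Bound the supremum over $P$ by the $U^{D_1+1}$ norm in $t$. This bounds a power of $\mathcal{B}(f)$ by an expression of the form
\begin{equation}\label{eqn:PET}
\int\Big|\iint\Psi(t)\prod_if_i(z+q_i(t))\,dz\,dt\Big|\,dh.
\end{equation}
Here $h$ ranges over a bounded set of parameters, and $\Psi,f_i$ are standard functions that may depend on $h$. Initially the $q_i$ are the maps $-\gamma_d(t+\omega\cdot h)$, and each $f_i$ is $f$ or $\bar f$. We regard the $q_i$ as polynomials in $t$ whose coefficients are polynomials in $h$. They have the form
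\begin{equation}\label{eqn:form}
q_i(t)=\sum_{a=0}^dc_{i,a}(h)\,\gamma_d^{(a)}(t),
\end{equation}
and no two of them differ by a constant in $t$, since $d\ge2$. Translating $z$, we arrange that $q_0=0$.

Suppose that some $q_i$ has degree at least two. Apply the Cauchy--Schwarz inequality in $z$ to remove $f_0$. This introduces a new parameter $h'$ and replaces each other factor by
\[ f_i(z+q_i(t+h'))\overline{f_i(z+q_i(t))}. \]
If $q_i$ has degree one, merge these two factors into one function of $z+q_i(t)$. The new family again has the form \eqref{eqn:form} and has nonconstant differences. Choose a member of least degree $e$ as the new $q_0$, and subtract it from all members by translating $z$.

Let $w_{e'}$ be the number of distinct leading coefficients among the members of degree $e'\ge1$. The step just described preserves $w_{e'}$ for $e'>e$ and lowers $w_e$ by one. So $(w_d,\dots,w_1)$ decreases lexicographically. After a bounded number of steps all members have degree at most one.

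A merged function is always attached to a member of degree at most one. Hence some function in the final family is still $f$ or $\bar f$. Translate $z$ so that it is $f_0$, and absorb constant terms into the other functions. By \eqref{eqn:form} the other members are then $\lambda_i(h)te_d$, $1\le i<r$, with nonzero polynomials $\lambda_i$.

By \eqref{eqn:sublevel}, all $|\lambda_i(h)|\ge\theta$ outside a set of $h$ of measure $O(\theta^c)$. For such $h$, substitute
\[ z\mapsto z+(s_0+\dots+s_{r-1})e_d,\qquad t\mapsto t-\sum_{i\ge1}s_i/\lambda_i, \]
and average over $s\in[0,1]^r$. Now $\Psi$ is independent of $s_0$, the factor $f_i$ is independent of $s_i$ for $i\ge1$, and $|t|\lesssim1/\theta$. By \eqref{eqn:box2}, the expression \eqref{eqn:PET} is $\lesssim\theta^c+\theta^{-1}\|f\|_{V,\dots,V}$. It remains to optimize $\theta$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $F$ be a dual function, let $r\ge1$ be bounded, and let $V_1,\dots,V_r\in\{V,\R^d\}$. If $\|F\|_{V_1,\dots,V_r,V}\ge1/M$, then
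\[ \|F\|_{V_1,\dots,V_r,\R^d,\dots,\R^d}\ge1/M \]
with a bounded number $l$ of copies of $\R^d$.
\end{lemma}

\begin{proof}
Write $w=(w',w_d)$. For $h\in V_1\times\dots\times V_r$ put $c_h(w')=\int\Delta_hF(w',w_d)\,dw_d$. This is a standard function of $(h,w')$, and the hypothesis says that
\[ \iint\Delta_hF(w)\overline{c_h(w')}\,dw\,dh\ge1/M. \]
In the factor $F(w+h_1+\dots+h_r)$ write $F=\int F^t\,dt$. Every other factor of $\Delta_hF(w)$ is independent of some $h_i$. Apply \eqref{eqn:box1} for fixed $(w,t)$, and then H\"older's inequality. We get
\[ \iiiint\prod_\omega\mathcal{C}^{|\omega|}F^t\Big(w+\sum_ih_i^{\omega_i}\Big)\,\overline{C_{h^0,h^1}(w')}\,dt\,dw\,dh^0dh^1\ge1/M, \]
where $C_{h^0,h^1}=\prod_\omega\mathcal{C}^{|\omega|}c_{h^\omega}$. Put $z=w+\gamma_d(t)$. For fixed $h^0,h^1$, the product of the factors $F^t$ equals $g'(z)e^{iP_z'(t)}$, with $g'$ standard and $\deg P_z'\le D_1$. Since $w'=z'-\gamma_{d-1}(t)$, it follows that
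\[ \iint\mathcal{B}(C_{h^0,h^1})\,dh^0dh^1\ge1/M, \]
where $\mathcal{B}$ is now taken in dimension $d-1$. By the induction hypothesis, for some bounded $l$,
\[ \iint\|C_{h^0,h^1}\|_{U^l(\R^{d-1})}^{2^l}\,dh^0dh^1\ge1/M. \]
Expand the norm, fix a suitable $h^1$, and write $h=h^0$. Only the factor with $\omega=0$ depends on all the $h_i$. Thus
\[ \Big|\iiint\Delta_{a'}c_h(w')\prod_ib_i(w',a',h)\,dh\,dw'\,da'\Big|\ge1/M, \]
where $a'\in(\R^{d-1})^l$, and $b_i$ is bounded and independent of $h_i$.

Insert the definition of $c_h$ into each of the $2^l$ factors of $\Delta_{a'}c_h$. This introduces integration variables $y_\nu\in\R$ for $\nu\in\{0,1\}^l$. Substitute $y_\nu=w_d+\nu\cdot a''+\theta_\nu$, where $a''\in\R^l$ and $\theta_\nu=0$ for $|\nu|\le1$. This change of variables has Jacobian one. With $a=(a',a'')\in(\R^d)^l$ and
\[ G_{a,\theta}(w)=\prod_\nu\mathcal{C}^{l-|\nu|}F(w+\nu\cdot a+\theta_\nu e_d), \]
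we obtain
\[ \Big|\iiiint\Delta_hG_{a,\theta}(w)\prod_ib_i\,dh\,dw\,da\,d\theta\Big|\ge1/M. \]
All variables range over bounded sets. By \eqref{eqn:box2} and H\"older's inequality, some $\theta$ satisfies
\[ \int\|G_{a,\theta}\|_{V_1,\dots,V_r}^{2^r}\,da\ge1/M. \]
The left side is a Gowers inner product of translates of $F$ along $V_1,\dots,V_r,\R^d,\dots,\R^d$. The Gowers--Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We apply Lemma \ref{lem:PET}, and then use Lemma \ref{lem:lower} to remove the copies of $V$ one at a time. This gives a bounded $s\ge1$ such that every dual function satisfies
\begin{equation}\label{eqn:control}
\|F\|_2\ge1/M\quad\Longrightarrow\quad\|F\|_{U^{s+1}(\R^d)}\ge1/M.
\end{equation}

\subsection{Nilsequences}
We use the terminology of \cite{GT} and \cite[Section 2]{Len} for filtered nilmanifolds $G/\Gamma$, Mal'cev bases, complexity, Lipschitz norms and characters. The metric on $G$ is right invariant. We write $G_i$ for the filtration and $G_{(i)}$ for the lower central series.

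A map $\bg:\R^d\to G$ is \emph{polynomial} if $\log\bg(w)=\sum_\beta w^\beta Y_\beta$ with $Y_\beta\in\log G_{|\beta|}$. Polynomial sequences on $\Z^d$ are the restrictions of such maps. A \emph{nilsequence} is a function $\Phi(\bg(w)\Gamma)$. We call it \emph{controlled} if the degree of the filtration is bounded, $\dim G\le\log M$, and the complexity and the Lipschitz norm of $\Phi$ are at most $M$.

The following routine operations preserve these bounds (see \cite[Appendices A and B]{Len}):
\begin{itemize}
\item taking products, and passing to subgroups and quotients that are rational of height at most $M$;
\item translating $\Phi$ by an element at distance at most $M$ from the identity;
\item approximating $\Phi$ uniformly, within any prescribed $1/M$, by a sum of at most $M$ functions that have vertical frequencies of size at most $M$.
\end{itemize}
We quote two theorems. In both, $0<\delta<1/10$, and $C$ depends only on the degree.

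\begin{thm}[{\cite[Theorem 1.2]{LSS}}]\label{thm:LSS}
Let $|f|\le1$ on $[N]=\{1,\dots,N\}$ and $\|f\|_{U^{s+1}[N]}\ge\delta$. Put $A=\exp((\log1/\delta)^C)$. Then
\[ \Big|\frac1N\sum_{y\in[N]}f(y)\overline{\Phi(\bg(y)\Gamma)}\Big|\ge1/A \]
for a nilsequence of degree $s$, dimension at most $\log A$, and complexity and Lipschitz norm at most $A$.
\end{thm}

\begin{thm}[{\cite[main theorem]{Len}}]\label{thm:Leng}
Let $G/\Gamma$ be an $s$-step filtered nilmanifold of dimension $e$ and complexity at most $1/\delta$. Let $\Phi$ have Lipschitz norm at most $1/\delta$ and a nonzero $G_{(s)}$-vertical frequency $\xi$ of size at most $1/\delta$. Put $A=\delta^{-Ce^C}$. Suppose that $N>A$ and that a polynomial sequence $\bg$ satisfies
\[ \Big|\frac1N\sum_{y\in[N]}\Phi(\bg(y)\Gamma)\Big|\ge\delta. \]
Then there are at most $e$ horizontal characters $\zeta_i:G\to\R$ of size at most $A$ such that $\|\zeta_i\circ\bg\|_{C^\infty[N]}\le A$, and such that $\xi$ vanishes on $G'_{(s)}$, where $G'=\bigcap_i\ker\zeta_i$.
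\end{thm}

Here $\|\sum_ja_j\binom yj\|_{C^\infty[N]}=\max_{j\ge1}N^j\operatorname{dist}(a_j,\Z)$. We need both theorems for real variables.

For Theorem \ref{thm:Leng}, suppose that $|\int_{-R}^R\Phi(\bg(t)\Gamma)\,dt|\ge1/M$ for a controlled nilsequence on $\R$. Sample at $t=-R+2Ry/N$. For large $N$, the nonconstant coefficients $a_j$ of all the finitely many candidates $\zeta\circ\bg$ are smaller than $1/2$. The conclusion then says that each $\zeta_i\circ\bg$ has oscillation at most $M$ on $[-R,R]$.

For Theorem \ref{thm:LSS} we use a variant of the lifting construction in \cite[Appendix C]{GTZ}.

\begin{lemma}\label{lem:real}
If $F$ is standard and $\|F\|_{U^{s+1}(\R^d)}\ge1/M$, then $|\langle F,\chi\rangle|\ge1/M$ for a controlled nilsequence $\chi$ on $\R^d$.
\end{lemma}

\begin{proof}
By approximation in $L^1$ we may assume that $F$ is continuous. Let $N$ be very large, and consider $F(y/N)$ for $y\in\Z^d$. If $B$ is a large constant multiple of $N$, then $y\mapsto\sum_iB^{i-1}y_i$ is a Freiman isomorphism of order two on a box containing the support. It therefore preserves the sum defining the Gowers norm, which is a Riemann sum for $\|F\|_{U^{s+1}}^{2^{s+1}}$. Its image lies in an interval of length $O(N^d)$. Theorem \ref{thm:LSS} gives a controlled nilsequence of degree $s$ with
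\[ \Big|N^{-d}\sum_{y\in\Z^d}F(y/N)\overline{\Phi(\bg(y)\Gamma)}\Big|\ge1/M, \]
where $M$ is independent of $N$. Let $\phi\in C_c^\infty(\R^d)$ have integral one, and put
\[ \chi(w)=\sum_{y\in\Z^d}\phi(y-Nw)\Phi(\bg(y)\Gamma). \]
By uniform continuity, $|\langle F,\chi\rangle|\ge1/M$ for large $N$. We show that $\chi$ is a controlled nilsequence.

Let $\widetilde G$ be the group of pairs $(u,\bh)$, with $u\in\R^d$ and $\bh:\R^d\to G$ polynomial, under the product
\[ (u,\bh)(u',\bh')=(u+u',\bh(\cdot+u')\bh'). \]
Let $\widetilde\Gamma$ be the subgroup where $u\in\Z^d$ and $\bh(\Z^d)\subset\Gamma$. Let $(X_j)$ be the Mal'cev basis of $G$. The Lie algebra of $\widetilde G$ has a basis consisting of the $d$ generators of translations and the elements $\binom y\beta X_j$, where $X_j\in\log G_i\setminus\log G_{i+1}$ and $|\beta|\le i$. Give the former weight $1$ and the latter weight $(s+1)i-|\beta|$.

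The weights define a filtration of degree at most $s(s+1)$, and the structure constants are rational of height at most $M$. Order the basis by weight, with the translations first. It is then a Mal'cev basis for $\widetilde G/\widetilde\Gamma$. This follows by induction on $i$, since integer valued polynomials are the integer combinations of the $\binom y\beta$. Also $\dim\widetilde G\lesssim1+\dim G$.

The function
\[ \widetilde\Phi((u,\bh)\widetilde\Gamma)=\sum_{y\in\Z^d}\phi(y+u)\Phi(\bh(y)\Gamma) \]
is well defined. Left multiplication by $(u',\bh')$ near the identity shifts the argument of $\phi$ by $u'$ and multiplies $\bh(y)$ by $\bh'(y+u)$. Only bounded values of $y+u$ matter, so $\widetilde\Phi$ has Lipschitz norm at most $M$. Finally, $\chi(w)=\widetilde\Phi((-Nw,\bg)\widetilde\Gamma)$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $F$ be a dual function with $|\langle F,\chi\rangle|\ge1/M$, where $\chi$ is a controlled nilsequence of step $s\ge2$. Then the same holds for a controlled nilsequence of step less than $s$.
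\end{lemma}

\begin{proof}
Write $\chi(w)=\Phi(\bg(w)\Gamma)$. Multiplying $\bg$ on the right by an element of $\Gamma$, we may assume that $\bg(0)$ is within distance $M$ of the identity. By Fourier expansion we may assume that $\Phi$ has a $G_{(s)}$-vertical frequency $\xi$ of size at most $M$. If $\xi=0$, pass to $G/G_{(s)}$.

Otherwise choose $X\in\log G_{(s)}$ such that $\Phi(\exp(uX)x)=e^{iu}\Phi(x)$ for all $u\in\R$. Then
\[ U\chi(z)=\int_{-R}^R\Phi(\bg_z(t)\Gamma)\,dt,\qquad\bg_z(t)=\exp(P_z(t)X)\,\bg(z-\gamma_d(t)). \]
The map $\bg_z$ is polynomial for the filtration in which each $G_i$ is repeated $\max(d,D_1)$ times. Since $\langle F,\chi\rangle=\langle g,U\chi\rangle$, we have $|U\chi(z)|\ge1/M$ on a subset of a fixed bounded set that has measure at least $1/M$.

Apply the real form of Theorem \ref{thm:Leng} for each such $z$. There are at most $M$ possible families $(\zeta_i)$, so one family works for a set of $z$ of measure at least $1/M$. We may take its members linearly independent. Since $s\ge2$, horizontal characters annihilate $\exp(\R X)$. So for these $z$, the polynomials $\zeta_i(\bg(z-\gamma_d(t)))$ have oscillation at most $M$ on $[-R,R]$. By \eqref{eqn:trans} for the moment curve, the polynomials $\zeta_i\circ\bg$ on $\R^d$ have coefficients bounded by $M$.

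We now factor $\bg$ as in \cite{GT}. By Cramer's rule there are $Y_i\in\log G$ with $|Y_i|\le M$, such that $\zeta_{i'}(\exp Y_i)$ is $1$ for $i=i'$ and $0$ otherwise. Put
\[ \mathbf{e}(w)=\exp\Big(\sum_i\zeta_i(\bg(w))Y_i\Big),\qquad\bg'=\mathbf{e}^{-1}\bg. \]
Then $\bg'$ takes values in $G'=\bigcap_i\ker\zeta_i$. It is polynomial after each $G_i$ is repeated a bounded number of times. Near the support of $F$, the map $\mathbf{e}$ is bounded by $M$ and has Lipschitz constant at most $M$.

Take a smooth partition of unity at a sufficiently small scale $1/M$, and replace $\mathbf{e}$ by a constant on each piece. Select one piece and expand its cutoff in a Fourier integral. This gives $v\in\R^d$ and $\mathbf{e}_0\in G$ within distance $M$ of the identity such that
\[ \Big|\int F(w)\,\overline{e^{iv\cdot w}\,\Phi(\mathbf{e}_0\bg'(w)\Gamma)}\,dw\Big|\ge1/M. \]
Since $\xi$ vanishes on $G'_{(s)}$, the function $\Phi(\mathbf{e}_0\,\cdot)$ on $G'/(G'\cap\Gamma)$ descends to the quotient by $G'_{(s)}$. This quotient has step less than $s$. The linear phase is absorbed by taking the product with a circle.
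\end{proof}

\subsection{Proof of Theorem \ref{thm:inverse}}
Choose $P_z$ such that $\|Uf\|_1\ge\eta/2$, and consider the dual function $F=U^*Uf$. Since $\langle F,f\rangle=\|Uf\|_2^2$, we have $\|F\|_2\ge1/M$. By \eqref{eqn:control}, Lemma \ref{lem:real} and a bounded number of applications of Lemma \ref{lem:step}, $F$ correlates with a controlled nilsequence on a torus. Fourier expansion gives a real polynomial $Q$ of bounded degree with
\[ |\langle Uf,Ue^{iQ}\rangle|=|\langle F,e^{iQ}\rangle|\ge1/M. \]
So both $|Uf(z)|$ and $|Ue^{iQ}(z)|$ are at least $1/M$ on a set of measure at least $1/M$. For $z$ in this set, \eqref{eqn:vdc} shows that $P_z(t)+Q(z-\gamma_d(t))$ has derivative at most $M$ on $[-R,R]$.

Let $f_0=fe^{-iQ}$. Split $[-R,R]$ into at most $M$ intervals that are so short that these phases are essentially constant on each. For one of them, say $I$, the image $\sigma$ of Lebesgue measure on $I$ under $\gamma_d$ satisfies $\|\sigma*f_0\|_2\ge1/M$. Van der Corput's lemma gives $|\widehat\sigma(\xi)|\lesssim(1+|\xi|)^{-1/d}$, uniformly in $I$. Hence
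\[ \int_{|\xi|\le M}|\widehat{f_0}|^2\ge1/M, \]
and so $|\widehat{f_0}(\xi)|\ge1/M$ for some $\xi$. The polynomial $Q(w)+\xi\cdot w$ has the required property. \qed

\section{Proofs of auxiliary estimates}\label{sec:aux}

We use two classical facts about real polynomials $R$ of bounded degree on a cube $B$ of size comparable to one \cite[Propositions 2.1 and 2.2]{SW}:
\begin{gather}
\Big|\int_Be^{iR}\phi\Big|\lesssim\|\phi\|_{C^1}\big(1+\operatorname{osc}_BR\big)^{-c},\label{eqn:vdc}\\
|\{t\in B:|R(t)|\le\theta\sup_B|R|\}|\lesssim\theta^c\qquad(R\ne0).\label{eqn:sublevel}
\end{gather}
They transfer to all boxes by affine maps.

\begin{proof}[Proof of \eqref{eqn:growth}, \eqref{eqn:center} and \eqref{eqn:trans}]
If $R=\sum_\beta r_\beta t^\beta$, then $\|R\|_j$ is comparable to $\sum_{\beta\ne0}|r_\beta|2^{j\alpha\cdot\beta}$, by scaling and equivalence of norms. The same applies to $[Q]_{x,j}$. This gives \eqref{eqn:growth}, and \eqref{eqn:center} follows from it.

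For \eqref{eqn:trans}, rescale $I$ to unit size. The periods of a polynomial form a linear subspace, and the image of $\gamma$ spans $\R^\ell$. So $Q(x-\gamma(t))-Q(x)$ vanishes identically only if $Q$ is constant. By equivalence of norms there is $t_0$ with $\rho(t_0)\le1$ and
\[ \sup_{x\in I}|Q(x-\gamma(t_0))-Q(x)|\gtrsim[Q]_I. \]
Now apply \eqref{eqn:sublevel} in $x$.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:osc}, \eqref{eqn:decay} and \eqref{eqn:lip}]
Mollifying $K_0$ at scale $\theta$ changes it by $O(\theta^\varepsilon)$ in $L^1$, and gives a function with $C^1$ norm $O(\theta^{-C})$. By \eqref{eqn:vdc}, a suitable choice of $\theta$ and scaling,
\begin{equation}\label{eqn:osc0}
\Big|\int e^{iR}K_j\Big|\lesssim(1+\|R\|_j)^{-c}.
\end{equation}
The same holds for $|K_j|$. This implies \eqref{eqn:decay}, because
\[ 1+2^j\rho(\xi)\lesssim1+\|\xi\cdot\gamma\|_j\le(1+\|R\|_j)(1+\|R-\xi\cdot\gamma\|_j). \]

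For \eqref{eqn:osc}, let $\Lambda=\|R(\cdot,0)\|_j\ge1$ be attained at $t_0$. Apply \eqref{eqn:sublevel} to $v\mapsto R(t_0,v)-R(0,v)$. It shows that $\|R(\cdot,v)\|_j\ge\Lambda^{1/2}$ outside a proportion $O(\Lambda^{-c})$ of the box $\{\rho(v)\le2^i\}$. For the other $v$ use \eqref{eqn:osc0}.

Finally, \eqref{eqn:lip} follows from the mean value theorem applied to $\varphi_{j-L}$.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:tail}, \eqref{eqn:vector} and the bound for $\mathcal{M}$]
We follow \cite{DR}. Let $\omega_j^0=\mu_j*\varphi_j$, and let $\omega_j^l=\mu_j*(\varphi_{j-l}-\varphi_{j-l+1})$ for $l\ge1$. Fix $l$ and put $r_j=2^{j-l}\rho(\xi)$. By \eqref{eqn:decay} and the mean zero condition,
\[ |\widehat{\omega_j^l}(\xi)|\lesssim2^{-cl}\min(r_j,1/r_j)^c. \]
With all sums restricted to $|j|\le S$, write
\[ \sum_{j\ge i}\omega_j^l*f=\varphi_{i-l}*\sum_j\omega_j^l*f+E_if. \]
The first term is dominated by $\HL(\sum_j\omega^l_j*f)$. The multiplier of $E_i$ is
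\[ (1-\widehat{\varphi_{i-l}})\sum_{j\ge i}\widehat{\omega_j^l}-\widehat{\varphi_{i-l}}\sum_{j<i}\widehat{\omega_j^l}=O\big(2^{-cl}\min(r_i,1/r_i)^c\big). \]
By Plancherel's theorem, $\|\mathcal{H}_{\omega^l}\|_{2\to2}\lesssim2^{-cl}$. Summing over $l\le L$ gives $\|\mathcal{H}_\kappa\|_{2\to2}\lesssim1$.

We regard $\mathcal{H}_\kappa$ as a convolution operator with values in $\ell^\infty$. Its kernel satisfies H\"ormander's condition with constant $O(L)$:
\[ \sum_j\int_{\rho(x)>2\rho(y)}|\kappa_j(x-y)-\kappa_j(x)|\,dx\lesssim\sum_{2^{j+1}\ge\rho(y)}\min(1,2^{L-j}\rho(y))\lesssim L. \]
We recall the theorem of Benedek, Calder\'on and Panzone \cite{BCP}, whose proof applies to the doubling metric $\rho$. Suppose that a convolution operator between Banach valued functions has norm at most $A$ on one $L^r$, $1<r<\infty$, and satisfies H\"ormander's condition with constant $A$. Then it has norm $O(A)$ on every $L^p$, $1<p<\infty$.

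It follows that $\mathcal{H}_\kappa$ has norm $O(L)$ on $L^r$, and hence on $L^r(\ell^r)$ by Fubini's theorem. A second application gives the bound on $L^q(\ell^r)$, and hence on $L^q(\ell^q(\ell^r))$. A third gives \eqref{eqn:vector}. The same argument applies to $\sup_j|\varphi_j*f|$, and hence to $\HL$.

In the same way $\|\mathcal{H}_{\omega^l}\|_{p\to p}\lesssim l+1$. Interpolation with the $L^2$ bound improves this to $O(2^{-c_pl})$. Summing over $l>L$ gives \eqref{eqn:tail}. Summing over all $l$ shows that $\mathcal{H}_\mu$ is bounded on $L^p$, uniformly in $S$.

We have used only that the $\mu_j$ have bounded mass, mean zero, support in $\{\rho\le2^j\}$, and the Fourier decay \eqref{eqn:decay} with $R=0$. The measures $\nu_j=|\mu_j|-\|\mu_j\|\varphi_j$ have the same properties. Since the part of $\mathcal{M}f$ with $|j|\le S$ is at most $\mathcal{H}_\nu|f|+C\,\HL f$, the operator $\mathcal{M}$ is bounded on $L^p$.
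\end{proof}

\begin{thebibliography}{99}

\bibitem{AMPY} T. C. Anderson, D. Maldague, L. B. Pierce and P.-L. Yung, \emph{On polynomial Carleson operators along quadratic hypersurfaces}, arXiv:2211.15865.

\bibitem{Bec1} L. Becker, \emph{Maximal polynomial modulations of singular Radon transforms}, arXiv:2210.17263.

\bibitem{Bec2} L. Becker, \emph{A degree one Carleson operator along the paraboloid}, arXiv:2312.01134.

\bibitem{BDJST} L. Becker, F. van Doorn, A. Jamneshan, R. Srivastava and C. Thiele, \emph{Carleson operators on doubling metric measure spaces}, arXiv:2508.05563.

\bibitem{BD} L. Becker and P. Durcik, \emph{The shifted bilinear Hilbert transform}, arXiv:2603.20173.

\bibitem{BGH} D. Beltran, S. Guo and J. Hickman, \emph{On a planar Pierce--Yung operator}, preprint, 2024.

\bibitem{BCP} A. Benedek, A. P. Calder\'on and R. Panzone, \emph{Convolution operators on Banach space valued functions}, Proc. Nat. Acad. Sci. U.S.A. 48 (1962), 356--365.

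\bibitem{Ber} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987), 337--349.

\bibitem{Car} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

\bibitem{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. 84 (1986), 541--561.

\bibitem{Fef} C. Fefferman, \emph{Pointwise convergence of Fourier series}, Ann. of Math. 98 (1973), 551--571.

\bibitem{FK} N. Frantzikinakis and B. Kuca, \emph{Joint ergodicity for commuting transformations and applications to multiple recurrence}, Invent. Math. 239 (2025).

\bibitem{GHS} L. Grafakos, P. Honz\'ik and A. Seeger, \emph{On maximal functions for Mikhlin--H\"ormander multipliers}, Adv. Math. 204 (2006), 363--378.

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.

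\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012), 1231--1372.

\bibitem{GPRY} S. Guo, L. B. Pierce, J. Roos and P.-L. Yung, \emph{Polynomial Carleson operators along monomial curves in the plane}, J. Geom. Anal. 27 (2017), 2977--3012.

\bibitem{HL1} M. Hsu and V. Lie, \emph{On a Carleson-Radon transform (the non-resonant setting)}, arXiv:2411.01660.

\bibitem{HL2} M. Hsu and V. Lie, \emph{On the resonant Carleson-Radon transform in all dimensions. The degree one resonant case}, arXiv:2606.27219.

\bibitem{Hun} R. A. Hunt, \emph{On the convergence of Fourier series}, in: Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235--255.

\bibitem{Len} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, preprint, 2024.

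\bibitem{Lie} V. Lie, \emph{The polynomial Carleson operator}, Ann. of Math. 192 (2020), 47--163.

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, arXiv:1903.02592.

\bibitem{PY} L. B. Pierce and P.-L. Yung, \emph{A polynomial Carleson operator along the paraboloid}, Rev. Mat. Iberoam. 35 (2019), 339--422.

\bibitem{Ram} J. P. G. Ramos, \emph{The Hilbert transform along the parabola, the polynomial Carleson theorem and oscillatory singular integrals}, arXiv:1908.01833.

\bibitem{Roo} J. Roos, \emph{Bounds for anisotropic Carleson operators}, arXiv:1710.10962.

\bibitem{Sjo} P. Sj\"olin, \emph{Convergence almost everywhere of certain singular integrals and multiple Fourier series}, Ark. Mat. 9 (1971), 65--90.

\bibitem{Ste} E. M. Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993.

\bibitem{SW} E. M. Stein and S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. 8 (2001), 789--800.

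\bibitem{Zha} J. Zhang, \emph{Oscillatory integral operators along the paraboloid and applications}, arXiv:2610.14841.

\bibitem{Zhu} A. Zhu, \emph{Homogeneous polynomial Carleson operators along the paraboloid}, arXiv:2611.05931.

\bibitem{ZK} P. Zorin-Kranich, \emph{Maximal polynomial modulations of singular integrals}, arXiv:1711.03524.

\end{thebibliography}

\end{document}
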